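\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Jac}{\operatorname{Jac}}

\title[Holomorphic sectional curvature and polynomial growth]{Existence of holomorphic functions and algebraicity under nonnegative holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $M^n$ be a complete noncompact K\"ahler manifold with nonnegative holomorphic sectional curvature. Nothing is assumed about the Ricci curvature. We prove that $M$ has maximal volume growth if and only if it carries $n$ algebraically independent holomorphic functions with polynomial growth, and we give a sharp asymptotic lower bound for the number of such functions. In this case they form the ring of regular functions on a Zariski open subset of a rationally connected projective manifold. If the asymptotic volume ratio is close to one, $M$ is biholomorphic to $\C^n$. In complex dimension two, the ring is finitely generated without any volume assumption.

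The main analytic step is a scale invariant Poincar\'e inequality. As a consequence, the Harnack inequality, Gaussian heat kernel bounds and the Liouville theorem for harmonic functions hold under nonnegative holomorphic sectional curvature.
\end{abstract}
\maketitle

\section{\bf{Introduction}}
Let $M^n$ be a connected complete K\"ahler manifold, $p\in M$ and $r=d(p,\cdot)$. Write $\OO_d(M)$ for the space of holomorphic functions with $|f|\le C_f(1+r)^d$, and $\OO_P(M)=\bigcup_d\OO_d(M)$. We write $H\ge0$ if the holomorphic sectional curvature is nonnegative. We start from the three circle theorem of \cite{L1}.

\begin{theorem}[Liu]\label{liu}
If $H\ge 0$ and $f$ is holomorphic on $B(x,R)$, then $\log\sup_{B(x,s)}|f|$ is convex in $\log s$ for $s<R$. Consequently a nonzero $f\in\OO_d(M)$ vanishes to order at most $d$ at each point, and $\dim\OO_d(M)\le\dim\OO_d(\C^n)$.
\end{theorem}

This theorem was aimed at three conjectures of Yau \cite{Yau} on noncompact manifolds with nonnegative or positive bisectional curvature: the sharp dimension estimate, the finite generation of $\OO_P(M)$, and the uniformization conjecture. The first had been proved in \cite{Ni}\cite{CFYZ}. Liu proved the second in \cite{L3}, and the third for maximal volume growth in \cite{L4}. A proof of the third in general appears in the recent preprint \cite{O}. The central existence statement in this theory is the following, which confirmed a conjecture of Ni \cite{Ni}. See \cite{L2}\cite{L3}, and Mok \cite{Mo1} for the first theorem of this kind.

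\begin{theorem}[Liu]\label{liu2}
Let $M$ be complete and noncompact with nonnegative bisectional curvature, and suppose its universal cover does not split. Then $\OO_P(M)\ne\C$ if and only if $M$ has maximal volume growth. In this case $M$ is an affine variety.
\end{theorem}

By theorem \ref{liu}, the condition $H\ge0$ limits the supply of holomorphic functions. We ask whether it also produces them. The methods behind theorem \ref{liu2} are the heat flow, Cheeger--Colding theory and H\"ormander's estimate for functions. Each of them needs a lower bound on the Ricci curvature, which $H\geq 0$ does not give (see section 9).

\begin{definition}
The asymptotic volume ratio of $M$ is
$$\nu(M)=\limsup_{R\to\infty}\frac{Vol(B(p,R))}{Vol(B_{\C^n}(0,R))}.$$
We say that $M$ has maximal volume growth if $\nu(M)>0$.
\end{definition}

Our main results are the next two theorems.

\begin{theorem}\label{A}
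Let $M^n$ be a complete noncompact K\"ahler manifold with $H\ge0$. Then
$$\nu(M)\le\liminf_{d\to\infty}\frac{\dim\OO_d(M)}{\dim\OO_d(\C^n)}\le\limsup_{d\to\infty}\frac{\dim\OO_d(M)}{\dim\OO_d(\C^n)}\le C(n)\,\nu(M).$$
Moreover, $M$ has maximal volume growth if and only if $\OO_P(M)$ contains $n$ algebraically independent functions.
\end{theorem}

\begin{theorem}\label{B}
Let $M^n$ be a complete K\"ahler manifold with $H\ge0$ and maximal volume growth. There are a rationally connected projective manifold $X^n$, a divisor $P\subset X$ and a meromorphic map $\Phi:M\dashrightarrow X$ such that
\begin{itemize}
\item $\Phi$ is an open embedding outside a proper analytic subset of $M$;
\item $\Phi$ is a holomorphic map into $X\setminus P$ outside an analytic subset of codimension at least two;
\item $\Phi^*$ is an isomorphism from the ring of regular functions on $X\setminus P$ onto $\OO_P(M)$.
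\end{itemize}
\end{theorem}

\begin{remark}
Theorem \ref{B} is also a noncompact counterpart of Yau's conjecture that compact K\"ahler manifolds with $H>0$ are projective and rationally connected. That conjecture was proved by Yang \cite{Ya}, after Heier and Wong \cite{HW}.
\end{remark}

We deduce versions of the finite generation and uniformization conjectures for holomorphic sectional curvature.

\begin{cor}\label{fg}
If $M$ is a complete K\"ahler surface with $H\ge0$, then $\OO_P(M)$ is finitely generated.
\end{cor}

\begin{theorem}\label{U}
There is $\epsilon(n)>0$ with the following property. If $M^n$ is a complete K\"ahler manifold with $H\ge0$ and $\nu(M)>1-\epsilon(n)$, then there is a biholomorphism $M\to\C^n$ which identifies $\OO_P(M)$ with the polynomial ring.
\end{theorem}

\begin{remark}
For nonnegative Ricci curvature, the biholomorphism in theorem \ref{U} is due to Liu and Sz\'ekelyhidi \cite{LS}. Two questions are left open here. We do not prove finite generation for all $M$ when $n\ge3$, and we do not prove that the image of $\Phi$ contains a Zariski open set.
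\end{remark}

The substitute for a Ricci lower bound is the following theorem, in which no volume growth is assumed.

\begin{theorem}\label{PI}
Let $M^n$ be a complete K\"ahler manifold with $H\ge0$. For each ball $B$ of radius $s$ and each Lipschitz function $f$,
$$\int_B|f-\avg_Bf|^2\le C(n)s^2\int_B|\nabla f|^2 .$$
The parabolic Harnack inequality and two-sided Gaussian heat kernel bounds hold, with constants depending only on $n$. Positive harmonic functions on $M$ are constant, and harmonic functions of a given polynomial growth form a finite dimensional space.
\end{theorem}

\begin{remark}
The closest earlier results that we know concern compact manifolds with a positive lower bound on $H$. They are the eigenvalue estimates in \cite{WY}\cite{FWY} and the sharp volume bound in \cite{DS}. Their methods are different from ours.
\end{remark}

The proofs begin with a three circle theorem for quasi-plurisubharmonic functions. Applied to solutions of complex Monge--Amp\`ere equations, it gives theorem \ref{PI}, and a plurisubharmonic function $V$ with logarithmic growth and mass at least $\nu(M)$. The $L^2$ method with weight $V$ yields holomorphic $n$-forms, for which no Ricci bound is needed. Their quotients define $X$. We then extend $V$ to $X$ and construct functions there. Their pull-backs might have poles along divisors contracted by $\Phi$, and there might be infinitely many such divisors. We remove these poles with a uniform bound on the vanishing order of the Jacobian of $\Phi$, which again comes from the three circle theorem.

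Several ideas are borrowed. Concentration of Monge--Amp\`ere mass is due to Demailly; see \cite{DP}. The use of a Monge--Amp\`ere equation to study the Laplacian is suggested by Guo, Phong and Sturm \cite{GPS}. The construction of a birational model from pluricanonical forms follows the strategy of Mok \cite{Mo2} and Demailly \cite{De85}.

Section 2 constructs $V$, and section 3 proves theorem \ref{PI}. Section 4 treats pluricanonical forms and the upper bound in theorem \ref{A}. In section 5 we construct $X$ and extend $V$. Theorem \ref{A}, theorem \ref{B} and corollary \ref{fg} are completed in sections 6 and 7. Theorem \ref{U} is proved in section 8, and section 9 contains examples.

\section{\bf{The Three Circle Theorem and Monge--Amp\`ere Mass}}
From now on $M$ is complete with $H\ge0$, and $\nu=\nu(M)$. Put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\overline\partial$. Let $\theta$ be the multiple of the K\"ahler form which equals $dd^c|z|^2$ on $\C^n$, and let $\mu=\theta^n$. A Euclidean ball of radius $s$ then has measure $s^{2n}$, and
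$$d\chi\wedge d^c\chi\le|\nabla\chi|^2\theta,\qquad dd^cu\wedge\theta^{n-1}=\tfrac1{4n}\Delta u\,\mu .$$
We abbreviate plurisubharmonic to psh, and call $u$ $\theta$-psh if it is quasi-psh and $\theta_u=\theta+dd^cu\ge0$. Lelong numbers are normalized so that $\log|z|^2$ has Lelong number $1$. In sections 2--4, $C$ and $c$ are positive constants depending only on $n$.

\begin{lemma}\label{tc}
Let $M_u(x,s)=\max_{\overline B(x,s)}u$. If $u$ is $\theta$-psh on $M$, then $M_u(x,s)+s^2$ is convex in $\log s$. If $u$ is psh, then $M_u(x,s)$ is convex in $\log s$. In particular, a psh function $u\le\log^+r^2+O(1)$ has Lelong numbers at most $1$.
\end{lemma}
\begin{proof}
We adapt the maximum principle of \cite{L1}. Write $M(s)=M_u(x,s)$. Suppose $M(s)+s^2$ exceeds its chord $a\log s^2+b$ somewhere in $[s_1,s_2]$. Note that $a>0$. For small $\epsilon>0$ put $h(s)=a\log(s-\epsilon)^2+b-s^2$. The upper semicontinuous function $M-h$ attains its maximum over $[s_1,s_2]$ at an interior point $s_0$. Since $M$ is nondecreasing and $h$ is strictly concave, $h'(s_0)>0$. Hence $M(s)<M(s_0)$ for $s<s_0$, and $M(s_0)=u(q)$ for some $q$ with $d(x,q)=s_0$.

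Let $x_1$ be the point at distance $\epsilon/2$ from $x$ on a minimal geodesic to $q$, and let $\rho=\epsilon/2+d(x_1,\cdot)$. Then $\rho$ is smooth near $q$, and $u-h(\rho)$ has a local maximum at $q$. So $\theta+dd^ch(\rho)\ge0$ at $q$. In the direction $e_1=\frac1{\sqrt2}(\nabla\rho-\sqrt{-1}J\nabla\rho)$ this reads $h(\rho)_{1\bar1}\ge-2$. The Hessian comparison for $H\ge0$ (see \cite[section 2]{L1}) gives $\rho_{1\bar1}\le1/(2s_0-\epsilon)$. Thus
$$h(\rho)_{1\bar1}\le-\frac a{(s_0-\epsilon)^2}-1+\frac a{(s_0-\epsilon)(s_0-\epsilon/2)}-\frac{s_0}{s_0-\epsilon/2}<-2,$$
a contradiction. For psh $u$, apply this to $ku$ and let $k\to\infty$.
\end{proof}

We use the Bedford--Taylor calculus \cite{BT}. For a bounded $\theta$-psh function $\varphi$, put
$$m_j=\theta_\varphi^j\wedge\theta^{n-j},\qquad S_j=\theta_\varphi^j\wedge\theta^{n-1-j}.$$
If $G$ is a smooth function of $(x,\varphi(x))$ with compact support in $x$, then
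\begin{equation}\label{ibp}
\int G\,(m_{j+1}-m_j)=-\int dG\wedge d^c\varphi\wedge S_j .
\end{equation}
Suppose $\varphi$ has oscillation at most $A$ on $B(x,s+t)$, and $\chi$ is supported in this ball. Take $G=\chi^2(\varphi-\inf\varphi+A)$, with the infimum over the ball. The Cauchy--Schwarz inequality gives $\int\chi^2m_{j+1}\le\int(2\chi^2+4A|\nabla\chi|^2)m_j$. By iteration we obtain the Chern--Levine--Nirenberg inequality
\begin{equation}\label{cln}
m_j(\overline B(x,s))\le C(1+A/t^2)^n\mu(B(x,s+t)).
\end{equation}

Fix $x\in M$ and $0<s<R$. Let $\gamma(t)=t-1-\log t$ and $A=R^2\gamma(s^2/R^2)$. Define
\begin{equation}\label{env}
\varphi=\sup\{v:\ v\text{ is $\theta$-psh on }M,\ v\le0,\ v\le-A\text{ on }B(x,s)\}.
\end{equation}
Then $\varphi$ is $\theta$-psh and $-A\le\varphi\le0$. By balayage, $m_n=0$ on the open set $\{\varphi<0\}\setminus\overline B(x,s)$. Lemma \ref{tc}, applied between the radii $s$ and $R$, gives
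\begin{equation}\label{envb}
M_\varphi(x,t)\le-R^2\gamma(t^2/R^2)\quad(s\le t\le R),\qquad \varphi+A\le R^2\log^+\frac{d(x,\cdot)^2}{s^2}.
\end{equation}
In particular $\varphi<0$ on $B(x,R)$. The next lemma says that the volume of this ball has been moved into $\overline B(x,s)$, up to a small loss at infinity.

\begin{lemma}\label{gauss}
Let $\rho$ be smooth with $1\le\rho-d(x,\cdot)\le2$ and $|\nabla\rho|\le2$. For $0<\epsilon\le\frac1{16}$ put $g=e^{-\epsilon\rho^2/|\varphi|}$, with $g=0$ where $\varphi=0$. Then for $N\ge1$,
$$(1-8\epsilon)^n\int_{B(x,N)}g\,d\mu\le m_n(\overline B(x,s))+C(n,A,\epsilon)\,e^{-\epsilon N^2/A}\mu(B(x,N+2)).$$
\end{lemma}
\begin{proof}
Let $\eta$ be a cutoff function equal to $1$ on $B(x,N)$ and supported in $B(x,N+1)$, with $|\nabla\eta|\le2$. Put $w=-\varphi$ and $\xi=(\rho/w)dw$. Let $\langle\cdot,\cdot\rangle$ be the semipositive pairing of $1$-forms defined by $S_j$. By (\ref{ibp}) with $G=\eta^2g$,
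\begin{align*}
\int G(m_j-m_{j+1})&=\int g\Big(-\epsilon\eta^2\langle\xi,\xi\rangle+2\big\langle\epsilon\eta\,d\rho-\tfrac w\rho d\eta,\ \eta\xi\big\rangle\Big)\\
&\le8\epsilon\int Gm_j+\frac{2A^2}\epsilon\int g|\nabla\eta|^2m_j .
\end{align*}
On the support of $\nabla\eta$ we have $g\le e^{-\epsilon N^2/A}$. Apply (\ref{cln}) to the last term, and combine the inequalities for $j=0,\dots,n-1$. Finally, $\int Gm_n\le m_n(\overline B(x,s))$.
\end{proof}

To discard the error term we need a preliminary bound on volumes.

\begin{lemma}\label{vol}
For $0<s<R$, the envelope (\ref{env}) satisfies $\mu(B(x,R))\le m_n(\overline B(x,s))$. Moreover,
\begin{equation}\label{vd}
\mu(B(x,R))\le C(R/s)^{2n}\mu(B(x,s)),\qquad c\,\nu R^{2n}\le\mu(B(x,R))\le CR^{2n}.
\end{equation}
\end{lemma}
\begin{proof}
Take $s=\frac12$, $R=4$ and $\epsilon=\frac1{16}$. Lemma \ref{gauss}, (\ref{cln}) and (\ref{envb}) give, for $N\ge2$,
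\begin{equation}\label{pre}
\mu(B(x,2))\le C_0\mu(B(x,1))+C_0e^{-cN^2}\mu(B(x,N+2)),
\end{equation}
with $C_0=C_0(n)\ge4^n$. Let $D=C_0+1$, and fix an integer $N\geq 2$ with $C_0e^{-cN^2}D^{8(N+1)}\le1$. Call $(x,t)$ bad if $\mu(B(x,2t))>D\mu(B(x,t))$.

Suppose there is a bad pair. Then there is a bad pair $(x,t)$ such that no $(y,t')$ with $t'\le t/2$ and $y\in B(x,(N+2)t)$ is bad. Otherwise we would find bad pairs with radii tending to zero and centers in a compact set, which is impossible as $D>4^n$. Rescale so that $t=1$. For $1\le a\le N+2$, take a maximal $\frac12$-separated set $\{y_i\}$ in $B(x,a-\frac14)$. The balls $B(y_i,\frac14)$ are disjoint and lie in $B(x,a)$, while the balls $B(y_i,1)$ cover $B(x,a+\frac14)$. So $\mu(B(x,a+\frac14))\le D^2\mu(B(x,a))$. Hence $\mu(B(x,N+2))\le D^{8(N+1)}\mu(B(x,1))$, and (\ref{pre}) says that $(x,1)$ is not bad.

Therefore $\mu$ is doubling, and has polynomial growth. Letting $N\to\infty$ and then $\epsilon\to0$ in lemma \ref{gauss} gives the first assertion. By (\ref{envb}), $\varphi$ has oscillation at most $R^2\log4$ on $B(x,2s)$. So (\ref{cln}) and doubling give the first inequality in (\ref{vd}). The others follow by letting one radius tend to $\infty$ or to $0$.
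\end{proof}

\begin{prop}\label{V}
Let $V=\sup\{u:\ u\text{ is psh on }M,\ u\le\log^+r^2\}$. Then $V$ is psh, $0\le V\le\log^+r^2$, and $\int_M(dd^cV)^n\ge\nu$.
\end{prop}
\begin{proof}
Define $V_R$ in the same way, using $R^{-2}\theta$-psh functions. The obstacle is continuous, so $V_R$ is $R^{-2}\theta$-psh. It decreases to $V$ as $R\to\infty$. Take $x=p$ and $s=1$ in (\ref{env}), and put $v=(\varphi+A)/R^2$. By (\ref{envb}), $v\le V_R$, and both functions vanish on $\overline B=\overline B(p,1)$. The Monge--Amp\`ere measure of $\max(v,V_R)$ dominates that of $v$ on $\{v\ge V_R\}$. So by lemma \ref{vol},
$$(R^{-2}\theta+dd^cV_R)^n(\overline B)\ge R^{-2n}m_n(\overline B)\ge R^{-2n}\mu(B(p,R)).$$
The measures on the left converge weakly to $(dd^cV)^n$, and $\overline B$ is compact.
\end{proof}

\section{\bf{The Poincar\'e Inequality}}
We first show that a $\theta$-psh function cannot look like a large step function.

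\begin{lemma}\label{L1}
If $\varphi$ is $\theta$-psh on $M$ and $0\le\varphi\le\Lambda$ with $\Lambda\ge16$, then on each unit ball $B=B(o,1)$,
$$\avg_B\,(\sup_B\varphi-\varphi)\le C\Lambda/\log\Lambda .$$
\end{lemma}
\begin{proof}
Put $F_x(s)=M_\varphi(x,s)+s^2$ and $\NN(x,s)=F_x(2s)-F_x(s)$. By lemma \ref{tc}, $\NN$ is nondecreasing in $s$. Let $\tau=2^{-18}$. Given $x$ and $s$, let $y$ be a maximum point of $\varphi$ on $\overline B(x,s/4)$. For $z\in B(y,\tau s)$, inclusions of balls give
\begin{gather*}
18\,\NN(z,\tau s)\le F_z(s)-F_z(\tau s)\le F_x(2s)-F_x(s/4)\le3\NN(x,s),\\
\NN(x,s)\le F_z(4s)-F_z(s/2)\le3\NN(z,2s).
\end{gather*}
Thus $\NN(x,s)\le6(\NN(z,2s)-\NN(z,\tau s))$. Averaging in $z$ and using (\ref{vd}),
$$\NN(x,s)\le C\avg_{B(x,s)}\big(\NN(\cdot,2s)-\NN(\cdot,\tau s)\big).$$
Integrate over $x\in B$, use Fubini's theorem and (\ref{vd}), and sum over $s=2^{-j}$, $j\ge0$. Both sides telescope, and we get
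$$\int_B(F_x(2)-\varphi(x))\,d\mu(x)\le C\int_{B(o,2)}\NN(z,2)\,d\mu(z).$$
Here $F_x(2)\ge\sup_B\varphi$. Since $0\leq F_z\le2\Lambda$ on $(0,\sqrt\Lambda]$, convexity gives $\NN(z,2)\le C\Lambda/\log\Lambda$.
\end{proof}

Conversely, a step function with small energy is close to a $\theta$-psh function. This gives the following.

\begin{prop}\label{qp}
For $\kappa\in(0,1)$ there are $N,\delta_0>0$, depending only on $n$ and $\kappa$, with the following property. Let $B=B(o,1)$ and let $f$ be locally Lipschitz. If $\{f\le0\}$ and $\{f\ge1\}$ both meet $B$ in measure at least $\kappa\mu(B)$, then $\int_{B(o,N)}|\nabla f|^2d\mu\ge\delta_0\mu(B)$.
\end{prop}
\begin{proof}
Suppose there is a sequence of counterexamples $(M,o,f)$ with $N\to\infty$ and $\delta_0\to0$. We omit the index, and $o(1)$ refers to this sequence. Fix $\Lambda$ so large that the bound in lemma \ref{L1} is less than $\kappa(\Lambda-2)/2$. Fix $\lambda>0$ such that $\lambda^2\Lambda$ is small in terms of $n$. Below, $K$ denotes constants depending only on $n$ and $\kappa$.

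Let $\chi=e^{-\lambda\rho}/\mu(B)$, with $\rho$ as in lemma \ref{gauss} for the center $o$. By (\ref{vd}), $\int\chi\,d\mu\le K$. Divide $[0,1]$ into $k$ equal open intervals. The preimage under $f$ of one of them has $\chi\mu$-measure at most $K/k$. Truncate $f$ to this interval, rescale its values to $[0,\Lambda]$, and cut it off near $\partial B(o,N)$. If $k\to\infty$ slowly, the new functions $f:M\to[0,\Lambda]$ satisfy
\begin{equation}\label{step}
\int\chi|\nabla f|^2d\mu+\int_{\{0<f<\Lambda\}}\chi\,d\mu=o(1).
\end{equation}
Each of $\{f=0\}$ and $\{f=\Lambda\}$ fills at least the fraction $\kappa$ of $B$.

Let $\delta\in(0,1)$ be fixed along the sequence. There is a $\theta$-psh function $\varphi$ with
$$\theta_\varphi^n=q^n\mu,\qquad q=e^{(\varphi-f)/\delta},\qquad0\le\varphi\le\Lambda .$$
Indeed, $0$ is a subsolution and $\Lambda$ is a supersolution. The Dirichlet problem for this equation is solvable on coordinate balls \cite{Ce} and obeys the comparison principle. So the envelope of all subsolutions below $\Lambda$ is a solution. The inequality for mixed Monge--Amp\`ere measures \cite{Di} gives
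\begin{equation}\label{mixed}
m_j\ge q^j\mu,\qquad0\le j\le n.
\end{equation}
By (\ref{cln}) and (\ref{vd}), the measures $m_j$ have polynomial growth and $\int\chi m_j\le K$. The energies $d\varphi\wedge d^c\varphi\wedge S_j$ also have polynomial growth, by (\ref{ibp}). So we may integrate by parts against $\chi$.

By (\ref{mixed}) with $j=1$, $\Delta\varphi\ge4n(\varphi-f)/\delta$. Test this against $\chi\psi$, where $\psi=(\varphi-f)^+$. We find $\int\chi\psi^2\le C\int\chi|\nabla f|^2+C\lambda^2\int\chi\psi^2$. Thus $\int\chi\psi^2=o(1)$, and hence
\begin{equation}\label{plus}
\int\chi(q^n-1)^+d\mu=o(1).
\end{equation}

\begin{claim}
$Q:=\int\chi|q^n-1|\,d\mu\le K\sqrt\delta+o(1)$.
\end{claim}
\begin{proof}
Let $T=\sum_{j<n}S_j$ and $L=\{\delta<\varphi<\Lambda-\delta\}$. Put
$$E=\int_L\chi\,d\varphi\wedge d^c\varphi\wedge T,\qquad m=\int_L\chi\,\theta\wedge T,\qquad Y=\sum_{j<n}\int|d\chi\wedge d^c\varphi\wedge S_j|.$$
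By (\ref{ibp}), $|\int\chi(m_j-\mu)|\le Y$ for all $j$. With (\ref{plus}), this gives $Q\le Y+o(1)$. Taking $G=\chi\varphi$ in (\ref{ibp}) and summing over $j$, we get
$$E\le\Lambda(Q+Y)\le2\Lambda Y+o(1).$$
On $L\cap\{f=0\text{ or }\Lambda\}$ we have $|q^n-1|\ge\frac12$. So $\int_L\chi\,d\mu\le2Q+o(1)$ by (\ref{step}). Using (\ref{mixed}) outside $L$,
$$\int_L\chi m_j\le\int\chi\,d\mu+Y-\int_{M\setminus L}\chi q^jd\mu\le\int_L\chi\,d\mu+Y+Q.$$
Hence $m\le CY+o(1)$.

Next choose a smooth $g:[0,\Lambda]\to[0,4\delta]$ with $g'\ge\delta/\Lambda$, and with $g'=1$ outside $(\delta,\Lambda-\delta)$. Take $G=\chi g(\varphi)$ in (\ref{ibp}). By the Cauchy--Schwarz inequality,
$$\int\chi g'(\varphi)\,d\varphi\wedge d^c\varphi\wedge S_j\le C\int\chi\Big(g+\lambda^2\frac{g^2}{g'}\Big)m_j\le K\delta .$$
So the weighted energy outside $L$ is at most $K\delta$. Now estimate $Y$ by the Cauchy--Schwarz inequality, separately on $L$ and on its complement:
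$$Y\le C\lambda\sqrt{Em}+K\sqrt\delta\le C\lambda\sqrt\Lambda\,Y+K\sqrt\delta+o(1).$$
By the choice of $\lambda$, the first term on the right is absorbed.
\end{proof}

Take $\delta$ small and go far along the sequence. By the claim, $|\varphi-f|\le1$ on $B$ outside a set of measure $\kappa\mu(B)/2$. Then $\sup_B\varphi\ge\Lambda-1$, while $\varphi\le1$ on a subset of $B$ of measure $\kappa\mu(B)/2$. This contradicts lemma \ref{L1}.
\end{proof}

\begin{proof}[Proof of theorem \ref{PI}]
Let $f_B$ denote a median of $f$ on a ball $B$ of radius $s$. Let $B'\subset B$ be a ball of radius $s/2$. By (\ref{vd}) and proposition \ref{qp} with a suitable $\kappa(n)$, after rescaling,
$$|f_{B'}-f_B|\le Cs\big(\avg_{NB}|\nabla f|^2\big)^{1/2}.$$
For $y\in B$, sum this along $2B\supset B(y,s)\supset B(y,s/2)\supset\cdots$. Then $|f(y)-f_{2B}|^2$ is at most $Cs^2$ times the maximal function of $1_{3NB}|\nabla f|^2$ at $y$. The weak $(1,1)$ inequality gives
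$$\avg_B|f-f_{2B}|\le Cs\big(\avg_{3NB}|\nabla f|^2\big)^{1/2}.$$
On a geodesic space with a doubling measure, this implies the $L^2$ Poincar\'e inequality on balls \cite[sections 5 and 9]{HK}. By the theorem of Grigor'yan and Saloff-Coste, doubling and the Poincar\'e inequality together are equivalent to the parabolic Harnack inequality, and to two-sided Gaussian bounds \cite[chapter 5]{SC}. The Liouville property follows. The same two hypotheses give finite dimensionality, by Colding and Minicozzi \cite{CM}.
\end{proof}

\section{\bf{Pluricanonical Forms with Polynomial Growth}}
We will use three standard consequences of (\ref{vd}) and theorem \ref{PI}; see \cite{SC}.
\begin{itemize}
\item[(P1)] If $u\ge0$ and $\Delta u\ge-s^{-2}u$ on $B(x,2s)$, then $\sup_{B(x,s)}u^a\le C(n,a)\avg_{B(x,2s)}u^a$ for every $a>0$.
\item[(P2)] There is $a=a(n)>0$ such that, if $u\ge0$ is superharmonic on $B(x,4s)$ and $B=B(x,s)$, then
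$$\big(\avg_Bu^a\big)^{1/a}+\frac{s^2}{\mu(B)}\int_B(-\Delta u)\le C\inf_Bu .$$
\item[(P3)] For $R>0$ there is a smooth $\psi_R$ with $|\psi_R-\log(1+r^2/R^2)|\le C$ and $|\Delta\psi_R|\le CR^{-2}$.
\end{itemize}
Here (P2) combines the weak Harnack inequality with the lower bound for the Dirichlet Green function. For (P3), apply the heat semigroup at time $R^2$ to the $R^{-1}$-Lipschitz function $\log(1+r^2/R^2)$, and use the Gaussian bounds for the heat kernel and its time derivative.

\begin{definition}
For $m\ge0$, let $\PP^m_d$ be the space of holomorphic sections $s$ of $K_M^m$ with $|s|=O((1+r)^d)$. Let $\PP^m=\bigcup_d\PP^m_d$.
\end{definition}

Since $H\ge0$, the scalar curvature is nonnegative. So $\log|s|$ is subharmonic for every holomorphic section $s$ of $K_M^m$. If $\nu>0$ and $t\geq n$, then (P1) and (\ref{vd}) give
\begin{equation}\label{l2}
\int_M|s|^2(1+r)^{-2t}d\mu<\infty\quad\Longrightarrow\quad s\in\PP^m_{t-n}.
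\end{equation}

\begin{prop}\label{dim}
For all $m\ge0$ and $d\ge1$, $\dim\PP^m_d\le Cd^n$. Moreover, $\limsup\limits_{d\to\infty}d^{-n}\dim\OO_d(M)\le C\nu$.
\end{prop}
\begin{proof}
Let $k=6(d+n)$ and $Q_R(s)=\int|s|^2(1+r^2/R^2)^{-k}d\mu$. Suppose that on a finite dimensional subspace $E\subset\PP^m_d$ we have
\begin{equation}\label{conc}
Q_R(s)\le C\int_{B(p,3R)}|s|^2d\mu .
\end{equation}
For $s\in E$ put $h=|s|^2e^{-2k\psi_R}$. By (P3) and (\ref{conc}), the integral of $h$ outside $B(p,C_1R)$ is at most $e^{Ck}C_1^{-2k}\int h$. Fix $C_1(n)$ so that this is at most $\frac12\int h$. Also $\Delta h\ge-CkR^{-2}h$, so (P1) gives $h(x)\le C\int h/\mu(B(x,R/\sqrt k))$. This bounds the Bergman density of $E$, whose integral over $B(p,C_1R)$ is at least $\frac12\dim E$. Therefore
\begin{equation}\label{berg}
\dim E\le C\int_{B(p,C_1R)}\frac{d\mu(x)}{\mu(B(x,R/\sqrt k))}\le Ck^n,
\end{equation}
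where the last step uses (\ref{vd}).

To obtain (\ref{conc}) we use the determinant argument of Li \cite{Li}. Let $E'\subset\PP^m_d$ have finite dimension $l$. On $E'$, $\det Q_R=O(R^{2(d+n)l})$ as $R\to\infty$. So $\det Q_{2R}\le2^{kl/2}\det Q_R$ for some $R$. Since $Q_{2R}\ge Q_R$, we have $Q_{2R}\le2^kQ_R$ on a subspace $E$ of dimension at least $l/2$. On $\{r\ge3R\}$, the weight of $Q_{2R}$ is at least $3^k$ times that of $Q_R$. Hence this region contributes at most $(2/3)^kQ_R(s)$ to $Q_R(s)$ for $s\in E$. This gives (\ref{conc}), and the first assertion.

For $E=\OO_d(M)$, (\ref{conc}) holds for every $R$. Indeed, theorem \ref{liu} gives $|f|\le\max(1,r/R)^d\sup_{B(p,R)}|f|$, and we apply (\ref{vd}) and (P1). Fix $R$ and let $d\to\infty$ in the first inequality of (\ref{berg}). Small balls have almost Euclidean volume, so
$$\limsup_{d\to\infty}d^{-n}\dim\OO_d(M)\le CR^{-2n}\mu(B(p,C_1R)).$$
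Now let $R\to\infty$.
\end{proof}

The next lemma is the analogue of a result of Mok \cite{Mo1}.

\begin{lemma}\label{div}
If $s\in\PP^m_d$, $0\ne s'\in\PP^m_{d'}$ and $f=s/s'$ is holomorphic, then $f\in\OO_{d+Cd'}(M)$.
\end{lemma}
\begin{proof}
Let $R$ be large. For a constant $K$ independent of $R$, the function $u=d'\log R+K-\log|s'|$ is nonnegative and superharmonic on $B(p,8R)$. Its infimum over $B(p,2R)$ is at most $d'\log R+O(1)$. For another such constant $K'$, the subharmonic function $(\log|f|-d\log R-K')^+$ is at most $u$ on $B(p,2R)$. By (P1) and (P2), it is at most $Cd'\log R+O(1)$ on $B(p,R)$.
\end{proof}

\section{\bf{The Algebraic Model}}
In sections 5--7 we assume $\nu>0$, unless stated otherwise. Constants may now depend on $M$ and on the choices made, but not on the parameter $k$. We use Demailly's form of the $L^2$ estimate \cite[Th\'eor\`eme 5.1]{De82}.

\begin{theorem}[Demailly]\label{dem}
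Let $e^{-\phi}$ be a metric with psh local weights on a line bundle over a complete K\"ahler manifold. Let $\Theta$ be the absolutely continuous part of its curvature. If $g$ is a $\overline\partial$-closed $(n,1)$-form with $L^2_{loc}$ coefficients in this bundle and $\int|g|^2_\Theta e^{-\phi}<\infty$, then $g=\overline\partial u$ with $\int|u|^2e^{-\phi}\le\int|g|^2_\Theta e^{-\phi}$.
\end{theorem}

We have no strictly psh weight yet. In the spirit of Donnelly and Fefferman \cite{DF}, we choose a cutoff function whose gradient is controlled by the weight.

\begin{lemma}\label{forms}
There are $\sigma_0,\dots,\sigma_n\in\PP^1$ such that the quotients $\sigma_i/\sigma_0$ are local coordinates at some point.
\end{lemma}
\begin{proof}
By proposition \ref{V}, there are coordinate balls $B'\Subset B''$ with $(dd^cV)^n(B')>0$. Let $V'$ be the balayage of $V$ in $B'$. It is psh and locally bounded, $V'\ge V$, and $V'=V$ outside $\overline{B'}$. Since $V'$ is maximal in $B'$, there is $y\in B'$ with $\gamma=V'(y)-V(y)>0$. Center the coordinates at $y$. By the Ohsawa--Takegoshi theorem, there is a holomorphic $h$ on $B''$ with
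$$\int_{B''}|h|^2e^{-2kV'}\le1,\qquad|h(y)|^2\ge ce^{2kV'(y)}.$$
Put $z_0=1$ and $\alpha_i=z_ih\,dz_1\wedge\dots\wedge dz_n$. Let $t=k(V'-V)$ and $\phi=kV+\log(e^{kV}+e^{kV'})$. Then $|\phi-k(V+V')|\le\log2$ and
$$dd^c\phi\ge e^t(1+e^t)^{-2}dt\wedge d^ct .$$
Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. The function $\chi(t)$ lies in $W^{1,2}$ and is supported in $\overline{B'}$. On $\{t\le2\}$ we have $e^{-\phi}\le Ce^{-2kV'}$. So theorem \ref{dem} solves $\overline\partial u_i=\overline\partial(\chi(t)\alpha_i)$ on $M$ with $\int|u_i|^2e^{-\phi}\le C$. The forms $\sigma_i=\chi(t)\alpha_i-u_i$ lie in $\PP^1$ by (\ref{l2}), and
$$\int_{B''}|\sigma_i-\alpha_i|^2e^{-k(V+V')}\le C .$$
On a fixed neighborhood of $y$ we have $V\le V(y)+\gamma/8$ and $V'\le V'(y)+\gamma/8$. By the Cauchy estimates, the $1$-jet of $\sigma_i-\alpha_i$ at $y$ is $O(e^{-3k\gamma/8})|h(y)|$, and $dh(y)=O(e^{k\gamma/8})|h(y)|$. Thus $d(\sigma_i/\sigma_0)(y)\to dz_i$ as $k\to\infty$.
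\end{proof}

Let $\KK$ be the field of all quotients $s/s'$, where $s,s'\in\PP^m$ for some $m$. It contains $\OO_P(M)$ and the algebraically independent functions $w_i=\sigma_i/\sigma_0$. Say $\sigma_i\in\PP^1_d$. Suppose $s_1/s',\dots,s_e/s'\in\KK$ are linearly independent over $\C(w)$, with $s_j\in\PP^m_{d'}$. The products of the $s_j$ with the monomials of degree $k$ in the $\sigma_i$ are then $e\binom{n+k}n$ independent elements of $\PP^{m+k}_{d'+kd}$. By proposition \ref{dim}, $e\le C(n)d^n$. So $\KK$ is a finite extension of $\C(w)$.

Choose a projective manifold $X\subset\mathbb{P}^N$ with function field $\KK$, and let $\omega_X$ be the Fubini--Study form. Clearing denominators, we represent the homogeneous coordinates by $s_0,\dots,s_N\in\PP^m$, with $s_0\neq0$. The meromorphic map
$$\Phi=[s_0:\dots:s_N]:M\dashrightarrow X$$
has generic rank $n$ and induces the identity of $\KK$. Fix $a\ge n+1$ such that $K_X(a)$ is globally generated. Fix a nonempty affine Zariski open set $X_0\subset X\cap\{s_0\ne0\}$ on which $K_X$ is trivial. Let $M_0$ be the set of points where $s_0\ne0$, $\Phi\in X_0$ and $d\Phi$ is invertible. It is the complement of a proper analytic subset.

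Let $\WW_k$ be the space of holomorphic sections $\sigma$ of $\Phi^*K_X(a)$ over $M_0$ with
$$\|\sigma\|^2_k=\int_{M_0}|\sigma|^2e^{-kV}\Phi^*\omega_X^n<\infty .$$
Regard $\sigma$ as a section of $K_M^{1+am}$. Up to a constant, its norm is $\int|\sigma|^2(\sum|s_i|^2)^{-a}e^{-kV}d\mu$. So $\sigma$ extends holomorphically to $M$, and by (\ref{l2}),
\begin{equation}\label{wk}
\WW_k\subset\PP^{1+am}_{k+C}.
\end{equation}
In particular $\WW_k$ has finite dimension.

\begin{lemma}\label{inj}
For $y\in M_0$ there is $\sigma\in\WW_k$ with $\|\sigma\|_k\le1$ and $|\sigma(y)|^2\ge c_ye^{kV(y)}$. The map $\Phi$ is injective on $M_0$. Each element of $\WW_k$ is the pull-back of a rational section of $K_X(a)$.
\end{lemma}
\begin{proof}
A local section with these bounds exists by the Ohsawa--Takegoshi theorem. Cut it off near $y$, and correct it by theorem \ref{dem}, using the weight
$$(a-n)\log\sum|s_i|^2+n\log\sum|\ell_j(s)|^2+kV$$
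on $K_M^{am}$. Here the $\ell_j$ form a basis of the linear forms vanishing at $\Phi(y)$. The curvature is at least $\Phi^*\omega_X$, and the correction vanishes at all points of $M_0$ over $\Phi(y)$. So we obtain $\sigma$ as required, and it vanishes at the other points of this fiber.

Suppose $y'\ne y$ is such a point, and let $\sigma'$ be the section constructed for $y'$. By (\ref{wk}), $\sigma/\sigma'\in\KK$. Since $\Phi$ is locally biholomorphic at $y$ and $y'$, this rational function and its reciprocal are both regular and zero at $\Phi(y)$. This is absurd, so $\Phi$ is injective on $M_0$. It follows that a section $0\ne\tau\in H^0(X,K_X(a))$ lies in $\WW_0$. Then $\sigma/\tau\in\KK$ for every $\sigma\in\WW_k$.
\end{proof}

We identify $M_0$ with a domain in $X_0$. We do not know that it is dense. Nevertheless $V$ extends.

\begin{prop}\label{ext}
There are a divisor $D=\{s_D=0\}\supset X\setminus X_0$, an integer $e>0$ and a psh function $\widetilde V$ on $X\setminus D$, such that $\widetilde V=V$ on $M_0\setminus D$ and $\widetilde V\le-e\log|s_D|^2+C$. Every element of $\OO_P(M)$ is regular on $X\setminus D$.
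\end{prop}
\begin{proof}
Let $\pi:\Omega\to X_0$ be the envelope of holomorphy of $M_0$. It is a Stein Riemann domain \cite{Ro}. Sections in $\WW_k$ extend to $\Omega$, since $K_X(a)$ is trivial on $X_0$. By the open mapping theorem, their suprema on a compact subset of $\Omega$ are controlled by their suprema on a compact subset of $M_0$. So the functions
\begin{equation}\label{uk}
u_k=\tfrac1k\log\sup\{|\sigma|^2:\ \sigma\in\WW_k,\ \|\sigma\|_k\le1\}
\end{equation}
are locally uniformly bounded above on $\Omega$, and $W=\max((\limsup u_k)^*,0)$ is psh. On $M_0$ we have $W\ge V$ by lemma \ref{inj}, and $W\le V$ by the mean value inequality. Let $f\in\OO_d(M)$ with $d$ a positive integer. After scaling $f$, the definition of $V$ gives $|f|^2\le e^{dV}$. The sections $f^j\tau\in\WW_{jd}$ then have bounded norms, so
\begin{equation}\label{fW}
|f|^2\le e^{dW}\quad\text{on }\Omega .
\end{equation}

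Define $\widetilde\WW_k$ as we defined $\WW_k$, with $(\Omega,W)$ in place of $(M_0,V)$. Restriction embeds it in $\WW_k$. So it has finite dimension and consists of rational sections.

Since $\Omega$ is Stein and $a\ge n+1$, the Ohsawa--Takegoshi--Manivel theorem \cite{De00} applies in the following form. Let $Y\subset X$ be cut out transversally by linear forms $\ell_1,\dots,\ell_q$ of norm one. A holomorphic section $\sigma$ over $\pi^{-1}Y$ extends to $\Omega$ with squared norm at most
$$C\int_{\pi^{-1}Y}|\sigma|^2e^{-kW}|d\ell_1\wedge\dots\wedge d\ell_q|^{-2},$$
whenever this integral is finite. Take $q=n$. For each $y\in\Omega$ we obtain $\sigma\in\widetilde\WW_k$, vanishing at the other points over $\pi(y)$, with
\begin{equation}\label{ot}
\|\sigma\|_k\le1,\qquad|\sigma(y)|^2\ge ce^{kW(y)} .
\end{equation}
Now $c$ is independent of $y$, by the compactness of $X$. As in lemma \ref{inj}, $\pi$ is injective. So we regard $\Omega$ as a domain in $X$.

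\begin{claim}
$\Sigma=X\setminus\Omega$ has measure zero.
\end{claim}
\begin{proof}
Suppose not. Fix $y\in\Omega$ with $\tau(y)\ne0$. Project $X$ to $\mathbb{P}^{n-1}$ from a general linear center through $y$. By the theorems of Bertini and Fubini, some fiber is a smooth connected transversal linear section $Y\ni y$ which meets $\Sigma$ in positive area.

Let $\alpha$ be a meromorphic $1$-form on the curve $Y$ whose only pole is a double pole at $y$. On $Y\cap\Sigma$ it is linearly independent of the holomorphic $1$-forms. So there is a bounded $(0,1)$-form $\xi$, supported in $Y\cap\Sigma$, which pairs to zero with all holomorphic $1$-forms but not with $\alpha$. By Serre duality, $\xi=\overline\partial g$ for a continuous function $g$ on $Y$. It is holomorphic on $Y\cap\Omega$, and $dg(y)\ne0$ by the residue formula. The bounded sections $g^j\tau$, $j\ge0$, extend to linearly independent elements of $\widetilde\WW_0$. This contradicts finite dimensionality.
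\end{proof}

Let $D$ contain $X\setminus X_0$ and the poles of all elements of $\widetilde\WW_1$. By (\ref{ot}) with $k=1$, we have $W\le-e\log|s_D|^2+C$ on $\Omega$ for some $e$. By the claim, the elements of every $\widetilde\WW_k$ are locally $L^2$ on $X\setminus D$, so they have no poles there. By (\ref{fW}), the same holds for $\OO_P(M)$.

Define $\tilde u_k$ on $X\setminus D$ by (\ref{uk}), using $\widetilde\WW_k$. The mean value inequality on balls of radius $c|s_D|$ gives $\tilde u_k\le-(e+n/k)\log|s_D|^2+C$. So $\widetilde V=(\limsup\tilde u_k)^*$ is psh and has the required bound. It equals $W$ on $\Omega\setminus D$, by (\ref{ot}) and the mean value inequality.
\end{proof}

\section{\bf{Existence of Holomorphic Functions}}
By proposition \ref{ext}, $e^{-\widetilde V}$ defines a singular metric $e^{-\phi}$ with psh weights on $L=\OO_X(eD)$. The measure $(dd^cV)^n$ does not charge analytic sets. So the non-pluripolar mass of $\phi$ is at least $\nu$, by proposition \ref{V}. We need two facts about metrics with positive mass.
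\begin{itemize}
\item For every line bundle $T$, the limit of $n!\,k^{-n}h^0(X,T\otimes L^k\otimes\mathcal{I}(k\phi))$ exists and is at least the non-pluripolar mass of $\phi$. This is due to Darvas and Xia \cite[Theorem 1.1]{DX}. In particular, $L$ is big.
\item There is a metric $\phi'\le\phi$ on $L$ whose curvature is a K\"ahler current. Indeed, \cite[Lemma 4.3]{DDL} gives $t\in(0,1)$ and a psh weight $\phi_1$ with $(1-t)\phi_1+t\phi_{\min}\le\phi$, where $\phi_{\min}$ has minimal singularities. Replace $\phi_{\min}$ by a smaller weight with K\"ahler curvature current.
\end{itemize}
The second fact provides $\delta>0$ and a psh function $u\le\widetilde V$ on $X\setminus D$ with $dd^cu\ge\delta\omega_X$.

\begin{prop}\label{jac}
There is an integer $b$ such that $\ord_x\Jac\Phi\le b$ at every point $x\in M$ where $\Phi$ is holomorphic.
\end{prop}
\begin{proof}
After permuting the coordinates, write $\Phi=[t_0:\dots:t_N]$ near $x$, with $t_0=1$. Let $Q$ be a homogeneous polynomial of degree $j$ which does not vanish identically on $X$. The function
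$$u_Q=u+\frac\delta j\log\frac{|Q(t)|^2}{|t|^{2j}}$$
is well defined and psh on $M_0\setminus D$, and is at most $V+O(1)$. So it extends to a psh function on $M$, whose Lelong numbers are at most $1$ by lemma \ref{tc}. The function $u-\delta\log|t|^2$ also extends to a psh function near $x$. Therefore $\ord_xQ(t)\le j/\delta$.

Choose coordinates $z$ at $x$. Assign to each $Q(t)$ its smallest exponent in the graded lexicographic order. The functions $Q(t)$ span a space of dimension at least $\binom{n+j}n$, so at least this many exponents occur. They all satisfy $|\alpha|\le j/\delta$, and a hyperplane contains at most $(1+j/\delta)^{n-1}$ such lattice points. So for some $j$ depending only on $n$ and $\delta$, there are $Q_1,\dots,Q_n$ with linearly independent exponents $\alpha_1,\dots,\alpha_n$. The smallest term of $\det(z_l\,\partial Q_i(t)/\partial z_l)$ is a nonzero multiple of $z^{\alpha_1+\dots+\alpha_n}$. Thus the Jacobian of $(Q_1(t),\dots,Q_n(t))$ vanishes to order at most $nj/\delta$ at $x$. By the chain rule, it is divisible by $\Jac\Phi$.
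\end{proof}

\begin{proof}[Proof of theorem \ref{A}]
The upper bound is in proposition \ref{dim}, and holds also when $\nu=0$. If $\OO_P(M)$ has transcendence degree $n$, then $\dim\OO_d(M)\ge cd^n$, so $\nu>0$.

Now assume $\nu>0$. Let $E_k$ be the space of regular functions $f$ on $X\setminus D$ with
\begin{equation}\label{Ek}
\int_X|f|^2e^{-k\widetilde V}|s_D|^{-2b}\omega_X^n<\infty .
\end{equation}
The theorem of Darvas and Xia, with $T=\OO_X(-bD)$, gives $\dim E_k\ge(\nu-o(1))k^n/n!$.

We show that each $f\in E_k$ is holomorphic on $M$. It is meromorphic, so it suffices to consider a general point $x$ of a prime divisor $Z\subset M$. The map $\Phi$ is holomorphic at $x$. If $\Phi(Z)\not\subset D$, there is nothing to prove. Otherwise $s_D\circ\Phi$ vanishes on $Z$, and proposition \ref{jac} gives $|\Jac\Phi|\ge c|s_D\circ\Phi|^b$ near $x$. Recall that $\Phi$ is injective on $M_0$ and $V$ is locally bounded. So (\ref{Ek}) shows that $f$ is $L^2$ near $x$, and hence holomorphic there.

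Also $f\tau\in\WW_k$. By (\ref{wk}) and lemma \ref{div}, $E_k\subset\OO_{k+C}(M)$, with $C$ independent of $k$. This proves the lower bound.

Finally, replace $b$ by a larger integer. Since the functions $s_i/s_0$ have poles only on $D$, we find $f\ne0$ with $fs_i/s_0\in E_k$ for all $i$. So the fraction field of $\OO_P(M)$ is $\KK$, which has transcendence degree $n$.
\end{proof}

\begin{proof}[Proof of theorem \ref{B}, except for rational connectedness]
Let $P\subset D$ be the union of the prime divisors along which some element of $\OO_P(M)$ has a pole. A general linear combination $f$ of finitely many such elements has a pole along every component of $P$. Let $S$ be the intersection of $P$ with the zero divisor of $f$. It has codimension at least two. If a prime divisor $Z\subset M$ is mapped into $P$, then it is mapped into $S$, because $f$ is holomorphic on $M$.

Let $X'\to X$ be a smooth projective modification, isomorphic over $X\setminus S$, in which the preimage of $S$ is a divisor. Its Jacobian vanishes on this divisor. So for every $Z$ as above, the induced map $\Phi':M\dashrightarrow X'$ satisfies
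$$\ord_Z\Jac\Phi'\le\ord_Z\Jac\Phi-1 .$$
The polar divisor $P'$ of $\OO_P(M)$ on $X'$ lies over $P$. Repeat this construction $b+1$ times. By proposition \ref{jac}, we reach a model, again called $(X,P,\Phi)$, in which no prime divisor of $M$ is mapped into $P$.

Let $M_1$ be the set where $\Phi$ is holomorphic. Its complement has codimension at least two. The preimage of $P$ in $M_1$ is a divisor or empty, so it is empty. Hence a regular function on $X\setminus P$ pulls back to a holomorphic function on $M$. This function lies in $\KK$, so it has polynomial growth by lemma \ref{div}. The reverse inclusion holds by the definition of $P$.
\end{proof}

\begin{proof}[Proof of corollary \ref{fg}]
Here we do not assume $\nu>0$. By theorem \ref{liu}, $\OO_P(M)$ has transcendence degree at most two. If the degree is two, then $\nu>0$, and $\OO_P(M)$ is the ring of regular functions on the complement of a divisor in a smooth projective surface. Such a ring is finitely generated, by a theorem of Zariski \cite{Za}.

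Suppose the degree is one, and let $f\in\OO_P(M)$ be nonconstant. Near a general point, all elements of $\OO_P(M)$ are functions of $f$. So $\dim\OO_d(M)\le d+1$ by theorem \ref{liu}. Counting dimensions as in section 5, we see that the fraction field of $\OO_P(M)$ is finite over $\C(f)$. Let $Y$ be the smooth projective curve with this function field. The integral closure of $\C[f]$ lies in $\OO_P(M)$, and defines a nonconstant holomorphic map $M\to Y$.

This map omits each point at which some element of $\OO_P(M)$ has a pole. Suppose there are two such points. A harmonic function on $Y$ with opposite logarithmic poles at them pulls back to a nonconstant harmonic function with logarithmic growth. This is impossible, since the Harnack inequality forces growth at least $r^\alpha$ for some $\alpha>0$. So there is just one such point, and $\OO_P(M)$ equals the integral closure of $\C[f]$, which is finitely generated.
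\end{proof}

\section{\bf{Rational Connectedness}}
We complete the proof of theorem \ref{B}. As in \cite{HW}, we use the maximal rationally connected fibration. The integration by parts below is a noncompact version of an argument of Zhang and Zhang \cite{ZZ}.

Suppose $X$ is not rationally connected. By \cite{GHS} and \cite{BDPP}, there is a dominant rational map from $X$ to a projective manifold $Z$ of dimension $q\ge1$ with $K_Z$ pseudoeffective. So $Z$ carries a bounded volume form which is locally $e^{\phi}|dz|^2$ with $\phi$ psh. Let $\Psi$ be its pull-back under the induced map $G:M\dashrightarrow Z$, and let $h=\Psi\wedge\theta^{n-q}/\theta^n$. Then $h$ is positive almost everywhere.

The function $h$ is locally bounded. Indeed, near any point of $M$ we may write $\Psi=e^{\tilde\phi}(\sqrt{-1})^{q^2}\eta\wedge\overline\eta$, where $\eta$ is a holomorphic $q$-form without zeros in codimension one. Then $\tilde\phi$ is psh outside an analytic set of codimension two, so it extends across this set.

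Work on the Zariski open set where $G$ is a holomorphic submersion, and suppose first that $\phi$ is smooth. Split $TM$ orthogonally into the vertical and horizontal subbundles of $G$. The two partial traces of the complex Hessian give $\Delta=\Delta_{\rm v}+\Delta_{\rm h}$. Let $e_1,\dots,e_q$ be a horizontal unitary frame. By the Bochner formula, $\Delta_{\rm h}\log h$ is at least a positive multiple of $\sum_{i,j\le q}R_{i\bar ij\bar j}$. This sum is a positive multiple of the average of $H$ over horizontal directions, so it is nonnegative. Hence $v=h^{2t-1}$ satisfies $\Delta_{\rm h}v\ge0$ for $t\ge1$.

Let $\zeta\ge0$ be a test function. Since $\Psi\wedge\theta^{n-q-1}$ is closed, $\int\zeta h\Delta_{\rm v}v=-\int h\nabla_{\rm v}\zeta\cdot\nabla v$. (Both sides are zero if $q=n$.) Subtracting this from Green's formula, we find
$$0\le\int\zeta h\Delta_{\rm h}v=-\int\zeta\nabla h\cdot\nabla v-\int h\nabla_{\rm h}\zeta\cdot\nabla v .$$
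Equivalently, $\int\zeta|\nabla h^t|^2\le-t\int h^t\nabla_{\rm h}\zeta\cdot\nabla h^t$. This inequality is linear in $\zeta$, so it is local. It extends to singular $\phi$ by decreasing regularization in charts of $Z$, because bounded decreasing sequences of quasi-psh functions with a common lower bound on the complex Hessian converge in $W^{1,2}_{loc}$. Taking $\zeta=\chi^2$ gives
$$\int\chi^2|\nabla h^t|^2\le4t^2\int|\nabla\chi|^2h^{2t},\qquad t\ge1 .$$
Analytic subsets have zero capacity and $h$ is locally bounded. So this holds for all cutoff functions $\chi$ on $M$. Moser iteration, with the Sobolev inequality supplied by (\ref{vd}) and theorem \ref{PI}, yields
$$\sup_{B(p,R)}h^{1/q}\le C\avg_{B(p,2R)}h^{1/q}.$$
Write $G=[f_0:\dots:f_l]$ with $f_i\in\OO_P(M)$, and put $u=\log\sum|f_i|^2$. Then $h^{1/q}\le C\Delta u$. Applying (P2) to $C\log R-u$, we see that the average above is $O(R^{-2}\log R)$. Thus $h=0$ almost everywhere, a contradiction. \qed

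\section{\bf{Uniformization}}
In this section we prove theorem \ref{U}. Let $\eta=\eta(n)\in(0,\frac12)$ be small, and put $\eta'=(2n+3)\eta$ and $c_0=\frac1{4(n+1)}$. Assume $\nu>1-\eta c_0^{n-1}$, so that $\nu>\frac12$. Let $\Phi:M_1\to X\setminus P$ be as in the proof of theorem \ref{B}. Constants depend only on $n$, unless stated otherwise.

\begin{claim}\label{jets}
For $x\in M_1$ and $l=0,1$, every $l$-jet of an $n$-form at $x$ is attained by an element of $\PP^1_{l+\eta'}$.
\end{claim}
\begin{proof}
First, $d\Phi(x)$ is invertible. Otherwise there are coordinates $w$ centered at $\Phi(x)$ with $\ord_x(w_n\circ\Phi)\ge2$. By theorem \ref{liu}, $\OO_k(M)$ injects into the $k$-jets at $x$. Its image lies in the span of the $w^\alpha$ with $|\alpha|+\alpha_n\le k$. By theorem \ref{A}, this forces $\nu\le\frac12$. Now write $\Phi=[f_0:\dots:f_N]$ with $f_i\in\OO_P(M)$. Then $u_0=\log\sum|f_i|^2$ is psh, has logarithmic growth, and is strictly psh near $x$.

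Let $E_k=\{f\in\OO_k(M):\ord_xf\ge(1-\eta)k\}$. Let $Z_k$ be the analytic set on which all elements of $E_k$ vanish to order at least $c_0k$. Suppose $Z_k$ contains a curve germ through $x$. Then the initial forms at $x$ of all elements of $E_k$ vanish to order at least $c_0k$ at one point of $\mathbb{P}^{n-1}$, namely a tangent direction of the curve. This imposes $(1+o(1))(c_0k)^{n-1}/(n-1)!$ conditions in each degree between $(1-\eta)k$ and $k$. So
$$\dim\OO_k(M)\le(1-n\eta c_0^{n-1}+o(1))k^n/n!,$$
which contradicts theorem \ref{A} for large $k$. Hence we can fix $k$ such that $x$ is isolated in $Z_k$.

Let $\{g_j\}$ be a basis of $E_k$. For small $\delta>0$ put
$$\phi=\frac{n+l}{(1-\eta)k}\log\sum|g_j|^2+\delta u_0 .$$
Its Lelong number is at least $n+l$ at $x$, and less than $1$ at all other points near $x$. By Skoda's integrability theorem, $e^{-\phi}$ is locally integrable on a punctured neighborhood of $x$. So we may cut off a local $n$-form and correct it by theorem \ref{dem}, without changing its $l$-jet. For small $\delta$ we have $\phi\le(n+l+\eta')\log^+r^2+O(1)$, and (\ref{l2}) gives the claim.
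\end{proof}

\begin{claim}\label{one}
If $\eta$ is small, then $\dim\PP^1_{\eta'}\le1$.
\end{claim}
\begin{proof}
Suppose $s,s'\in\PP^1_{\eta'}$ are independent. After subtracting a multiple of $s$ from $s'$, we may assume that $s'/s$ is a coordinate function centered at some point. Filter $\OO_k(M)$ by the vanishing order along the local hypersurface $\{s'/s=0\}$. This order is at most $k$. So there is a subspace $E$ of dimension at least $\dim\OO_k(M)/(k+1)$ whose nonzero elements all have the same order. The subspaces $(s')^is^{m-i}E$, $0\le i\le m$, of $\PP^m_{k+m\eta'}$ are independent. Take $m=[k/\eta']$ and let $k\to\infty$. Proposition \ref{dim} and theorem \ref{A} give $\nu/\eta'\le C$, which fails for small $\eta$.
\end{proof}

By these claims, $\PP^1_{\eta'}$ is spanned by a form $s$ with no zeros on $M_1$, and hence none on $M$. Divide the elements of $\PP^1_{1+\eta'}$ by $s$. By claim \ref{jets} and lemma \ref{div}, we obtain $F=(f_1,\dots,f_n):M\to\C^n$ of generic rank $n$, with $f_i\in\OO_a(M)$ and $a=1+C\eta'$. Fix $\eta$ so that $a\le\frac54$ and $a^n<2$.

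A nonconstant element of $\OO_a(M)$ has no critical points, by theorem \ref{liu}. So $F$ is locally biholomorphic. If $\KK$ has degree $e$ over $\C(f_1,\dots,f_n)$, then $\dim\OO_{ak+O(1)}(M)\ge e\binom{n+k}n$. By theorem \ref{liu}, $e\le a^n<2$. Hence $\Phi$ is a rational function of $F$, and $F$ is injective on a dense open set. Since $F$ is open, it is injective.

It remains to prove surjectivity. For a linear form $\ell$ on $\C^n$, let
$$N_{y,t}(\ell)=\sup_{B(y,t)}|\ell(F-F(y))| .$$
This is a norm in $\ell$. Let $\|\cdot\|_{y,t}$ be the dual norm on $\C^n$. By theorem \ref{liu}, $N_{y,t}/t$ is nondecreasing in $t$, and $N_{y,t}/t^a$ is nonincreasing.

\begin{claim}
There is $L=L(n)$ such that, if $\|w-F(y)\|_{y,t}\le1$, then $\|w-F(z)\|_{z,t/2}\le1$ for some $z\in B(y,Lt)$.
\end{claim}
\begin{proof}
Rescale so that $t=1$. Choose a Hermitian norm $|\cdot|$ on $\C^n$ comparable to $\|\cdot\|_{y,1}$ within a factor $C$. Let $L\ge1$, $z\in B(y,L)$, $s\le1$ and $|\ell|=1$. Since $B(y,L)\subset B(z,2L)\subset B(y,3L)$, the two monotonicity properties give
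\begin{equation}\label{N}
cL^{1-a}s^a\le N_{z,s}(\ell)\le CL^{a-1}s .
\end{equation}
Thus it suffices to find $z\in B(y,L)$ such that $\gamma=|w-F(z)|$ is at most $\gamma_0=c\,2^{-a}L^{1-a}$.

Put $f=\ell(F-F(z))$ and $A=\sup_{B(z,2s)}\operatorname{Re}f$. Theorem \ref{liu}, applied to $f/(2A-f)$, gives $|f/(2A-f)|\le\frac12$ on $B(z,s)$. So $A\ge\frac12N_{z,s}(\ell)$. Choose $\ell$ dual to $w-F(z)$, and let $s\le\frac12$. By (\ref{N}), there is $z'\in\overline B(z,2s)$ with
$$|w-F(z')|^2\le\gamma^2-c\gamma L^{1-a}s^a+CL^{2a-2}s^2 .$$
Define $s$ by $s^{2-a}=c'L^{4-4a}$, with $c'(n)$ small. As long as $\gamma\ge\gamma_0$, the move from $z$ to $z'$ decreases $\gamma$ by at least $\frac c4L^{1-a}s^a$. Start from $z=y$, where $\gamma\le C$. The total distance travelled before $\gamma\le\gamma_0$ is at most
$$CL^{a-1}s^{1-a}\le CL^{\frac14+\frac13}.$$
This is less than $L$ when $L$ is large, so all the moves stay in $B(y,L)$.
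\end{proof}

Given $w\in\C^n$, we have $\|w-F(p)\|_{p,t}\le1$ for some $t=O(1+|w|)$. Iterating the claim gives a Cauchy sequence whose limit $x$ satisfies $F(x)=w$ and $r(x)\le2Lt$. So $F$ is a biholomorphism and $r=O(1+|F|)$. Therefore each element of $\OO_P(M)$ is a polynomial in $F$. This proves theorem \ref{U}. \qed

\section{\bf{Examples}}
Our hypotheses do not imply the existence of a metric with nonnegative Ricci curvature.

\begin{prop}
For $k>n\ge2$, the total space of $\OO_{\mathbb{P}^{n-1}}(-k)$ has a complete K\"ahler metric with $H\ge0$ and maximal volume growth. It has no K\"ahler metric with nonnegative Ricci curvature.
\end{prop}
\begin{proof}
This manifold is the K\"ahler quotient of flat $\C^{n+1}$, at a positive level, by the circle action with weights $(1,\dots,1,-k)$. K\"ahler reduction does not decrease holomorphic sectional curvature; see for instance \cite{Zh}. The quotient is complete, and is asymptotic to the quotient at level zero, which is a cone of full dimension. Finally, the canonical bundle has degree $k-n>0$ on a line in the zero section.
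\end{proof}

These manifolds contain compact divisors. So in theorem \ref{B} one cannot conclude that $M$ is affine, and in theorem \ref{U} maximal volume growth alone is not enough.

The metrics $dd^c(1+|z|^2)^t$ on $\C^n$, $0<t\le1$, have $H\ge0$ and $\nu=t^n$. The coordinate functions have growth order $1/t$. So the lower bound in theorem \ref{A} is attained for every value of $\nu$ in $(0,1]$. For $n=1$ and $t<1$, the product of such a metric with $\mathbb{P}^1$ has $H>0$, $\OO_P\ne\C$ and $\nu=0$. Thus, in contrast with the case of positive bisectional curvature, one nonconstant function with polynomial growth does not force maximal volume growth.

\end{document}
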